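\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\En}{\mathcal E}
\newcommand{\bK}{\mathbf K}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Uniform Observability of Unfiltered Multidimensional\\ Finite Element Waves: Mesh Design for Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

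\begin{document}
\maketitle

\begin{abstract}
On uniform meshes, finite element approximations of the wave equation are not uniformly observable. Ervedoza, Marica and Zuazua showed that, for lowest-order schemes on an interval, a suitable choice of mesh removes this defect. Whether mesh design alone can do so in several dimensions, or for higher degrees, has remained open. We answer this question affirmatively. For every bounded Lipschitz domain in $\R^d$ and every degree $k$, we construct quasi-uniform simplicial meshes on which the standard conforming $P^k$ method is uniformly observable from a boundary layer a fixed number of cells thick, and from every neighborhood of the boundary. The result covers all discrete solutions, uses no filtering or numerical viscosity, and persists under leapfrog time stepping. It implies uniformly bounded controls and mesh-independent exponential decay of locally damped waves. The meshes are arbitrarily small quadratic deformations of periodic triangulations without flat bands, and we prove that such triangulations exist for all $d$ and $k$. For multilinear elements on a cube, the normal derivative on $d$ adjacent faces suffices. In contrast, for $k\ge2$ every smooth non-uniform grading of an interval leads to exponential loss when only one end is observed.
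\end{abstract}

\section{Introduction}
\subsection{Boundary Observability of Waves}
Let $\Omega\subset\R^d$ be a bounded domain, and let $u$ solve
\begin{equation}\label{eq:wave}
u_{tt}-\Delta u=0\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\partial\Omega\times(0,T).
\end{equation}
The energy $\En(u)=\frac12(\|\nabla u\|^2_{L^2(\Omega)}+\|u_t\|^2_{L^2(\Omega)})$ does not depend on time. Write
\[
\Sigma_\delta:=\{x\in\Omega:\dist(x,\partial\Omega)<\delta\}.
\]
If $\Omega$ is smooth and $T$ is large, then
\begin{equation}\label{eq:contobs}
\En(u)\le C\int_0^T\|\partial_\nu u\|^2_{L^2(\partial\Omega)}\dd t,
\qquad
\En(u)\le C_\delta\int_0^T\|u_t\|^2_{L^2(\Sigma_\delta)}\dd t ;
\end{equation}
see \cite{Lions,BLR}. These inequalities yield exact controllability, and exponential decay under damping near the boundary. To obtain the same conclusions for a numerical scheme with constants independent of the mesh size $h$, one needs discrete versions of \eqref{eq:contobs} that are uniform in $h$. On uniform meshes the classical schemes do not satisfy them, because they carry wave packets of frequency about $1/h$ with zero group velocity \cite{IZ,Z99,Z05}.

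\subsection{Motivation and Overview of Main Results}
\subsubsection{Motivation}
Most remedies either discard part of the discrete solution or alter the scheme. Ervedoza, Marica and Zuazua \cite{EMZ} found one that does neither. On an interval, finite differences and linear finite elements become uniformly observable when the grid is the image of a uniform one under a concave map. This raises the following problem:
\begin{quote}
\emph{Given a domain in $\R^d$ and a degree $k$, are there meshes on which the standard finite element method is uniformly observable with no filtering?}
\end{quote}
To our knowledge, no such meshes were known for $d\ge2$ or for $k\ge2$. General non-uniform grids, finite elements and fully discrete schemes all appear among the open directions in the study of discrete rays in \cite{BMZ}.

The general case has new difficulties. The dispersion relation has many branches, which may cross and which have saddle points as well as extrema. Discrete unique continuation can fail \cite{CMS}, so a branch might even be constant. Finally, a structured mesh cannot in general be fitted to $\partial\Omega$.

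\subsubsection{Overview of Main Results}
We prove the following; the precise statements are in Section~\ref{sec:main}.
\begin{enumerate}
\item \textbf{Absence of Flat Bands.} Stretch the Kuhn triangulation of $\R^d$ along the main diagonal. For all but finitely many stretching factors, no branch of the $P^k$ dispersion relation is constant (Theorem~\ref{thm:flat}).
\item \textbf{Uniform Observability without Filtering.} A small explicit bending of any periodic triangulation without constant branches gives mesh-uniform analogues of both inequalities in \eqref{eq:contobs}, on every bounded Lipschitz domain (Theorem~\ref{thm:main}). This is the principal result. Table~\ref{tab} compares it with earlier work.
\item \textbf{Observation on Part of the Boundary.} For multilinear elements on a cube, concave grids allow observation of the normal derivative on $d$ adjacent faces (Theorem~\ref{thm:cube}). For $k\ge2$ the corresponding statement is false already when $d=1$ (Theorem~\ref{thm:nogo}).
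\end{enumerate}

\begin{table}[ht]
\centering
\caption{Uniform observability of standard schemes, without filtering or viscosity.}\label{tab}
\begin{tabular}{lllll}
\toprule
Reference & Domain & Scheme & Mesh & Result\\
\midrule
Infante--Zuazua \cite{IZ} & interval & FD, $P^1$ & uniform & fails\\
Zuazua \cite{Z99} & square & FD & uniform & fails\\
Ayd{\i}n \cite{Aydin} & interval & $P^k$ & uniform & fails\\
Ervedoza--Marica--Zuazua \cite{EMZ} & interval & FD, $P^1$ & concave & holds\\
\textbf{Theorem~\ref{thm:main}} & \textbf{Lipschitz, any $d$} & \textbf{$P^k$, any $k$} & \textbf{bent} & \textbf{holds}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Related Works}
\textbf{Filtering and modified schemes.} Uniform estimates are known after Fourier truncation \cite{IZ,Z99}, for two-grid data \cite{IgZ}, with numerical viscosity \cite{TZ}, and for mixed methods \cite{CM,CMM}. On general meshes, resolvent conditions give uniform observability below a cutoff frequency that is $o(1/h)$ \cite{Erv,Miller}. Without such devices, the decay rate of a damped discretization may tend to zero with $h$ \cite{BIW}.

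\textbf{High-order elements.} Elements of degree $k\ge2$ have optical branches and stop bands \cite{Ain,MZquad}. Ayd{\i}n \cite{Aydin} recently characterized the one-dimensional nodal schemes that are uniformly observable on all meshes. Standard elements are not among them at any degree, and their observability constant grows exponentially on uniform meshes.

\textbf{Non-uniform meshes.} The rays of lowest-order schemes on smoothly mapped grids were studied in \cite{MZ,BMZ}. Along these rays the grading makes the discrete frequency drift, as a constant force does to the quasi-momentum of an electron in a crystal. This is the mechanism behind \cite{EMZ}, the work closest to ours, and it also underlies our construction. We make the drift follow a dense line in the Brillouin torus. We then capture it by a positive commutator of Rellich--Morawetz type, built from lattice translations. No information about group velocities or band crossings is needed.

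\subsection{Outline of the Paper}
Section~\ref{sec:setting} describes the schemes and the meshes. The results are stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs}. Section~\ref{sec:concl} concludes.

\section{Finite Element Waves on Bent Meshes}\label{sec:setting}
\subsection{Notation}
Fix $d,k\ge1$, a bounded Lipschitz domain $\Omega\subset\R^d$, and a ball $B_R\supset\overline\Omega$ centered at the origin. Functions are complex valued unless stated otherwise. We write $(u,v)=\int u\bar v$ and $\|u\|_U=\|u\|_{L^2(U)}$, and omit $U$ when it is the whole domain of $u$. For $\lambda\ge0$,
\[
\|u\|_\lambda^2:=\|\nabla u\|^2+\lambda^2\|u\|^2 .
\]
Positive constants $c,C$ never depend on $h$, on $\lambda$, or on the functions being estimated.

\subsection{The Discrete Equations and Their Energies}
For a finite-dimensional space $V_h\subset H^1_0(\Omega)$, define $A_h:V_h\to V_h$ by $(A_hu,v)=(\nabla u,\nabla v)$ for all $v\in V_h$. The Galerkin approximation of \eqref{eq:wave} is
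\begin{equation}\label{eq:semi}
u_{tt}+A_hu=0,\qquad u(t)\in V_h .
\end{equation}
It conserves $\En(u)$. The leapfrog scheme is
\begin{equation}\label{eq:leap}
u^{n+1}-2u^n+u^{n-1}+(\Delta t)^2A_hu^n=0 .
\end{equation}
With $D_tu^n:=(u^{n+1}-u^n)/\Delta t$, it conserves
\[
\En^{\Delta t}(u):=\tfrac12\|D_tu^n\|^2+\tfrac12\re(\nabla u^{n+1},\nabla u^n).
\]
Whenever \eqref{eq:leap} is used, we assume the strict CFL condition
\begin{equation}\label{eq:cfl}
(\Delta t)^2\|A_h\|\le4(1-\sigma),\qquad \Delta t\le1,
\end{equation}
with a fixed $\sigma\in(0,1)$.

\subsection{Periodic Patterns and Their Symbols}
A \emph{pattern} is a conforming triangulation $\mathcal T$ of $\R^d$ that is invariant under a lattice $\Lambda$ of rank $d$ and has finitely many simplices modulo $\Lambda$. Let $W_h$ be the space of compactly supported continuous functions that are polynomials of degree at most $k$ on each simplex of $h\mathcal T$.

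Let $\varphi_1,\dots,\varphi_q$ represent the Lagrange basis functions of $W_1$ modulo $\Lambda$. Let $\T=\R^d/2\pi\Lambda^*$, where $\Lambda^*$ is the dual lattice, carry the normalized measure. The Hermitian mass and stiffness symbols are
\[
\bM(\theta)_{ij}=\sum_{m\in\Lambda}e^{\mathrm i\theta\cdot m}(\varphi_j(\cdot-m),\varphi_i),\qquad
\bK(\theta)_{ij}=\sum_{m\in\Lambda}e^{\mathrm i\theta\cdot m}(\nabla\varphi_j(\cdot-m),\nabla\varphi_i).
\]
The first is positive definite. Set $\bH=\bM^{-1/2}\bK\bM^{-1/2}$. For $w=\sum_{m,j}w_{m,j}\varphi_j(\cdot/h-m)\in W_h$, put
\[
\widehat w(\theta):=h^{d/2}\bM(\theta)^{1/2}\sum_{m\in\Lambda}e^{-\mathrm i\theta\cdot m}(w_{m,j})_{j=1}^q .
\]
These transforms are dense in $L^2(\T;\mathbb C^q)$, and Parseval's identity gives
\begin{equation}\label{eq:parseval}
(w,v)=\int_\T\widehat v^{\,*}\widehat w\dd\theta,\qquad
(\nabla w,\nabla v)=h^{-2}\int_\T\widehat v^{\,*}\bH\widehat w\dd\theta .
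\end{equation}
The translation $S_mw:=w(\cdot+hm)$ multiplies $\widehat w$ by $e^{\mathrm i\theta\cdot m}$.

\begin{definition}
A number $\mu$ is a \emph{flat band} of $\mathcal T$, or of the pair $(\bK,\bM)$, if $\det(\bK(\theta)-\mu\bM(\theta))=0$ for all $\theta\in\T$.
\end{definition}

\subsection{Bent Meshes}
Fix $a\in\R^d$ such that $a\cdot m\ne0$ for all $m\in\Lambda\setminus\{0\}$. Almost every $a$ has this property. Set
\begin{equation}\label{eq:Q}
Q(x):=(a\cdot x)\,x-\tfrac12|x|^2a,\qquad\text{so that}\qquad DQ(x)=(a\cdot x)I+xa^{\mathsf T}-ax^{\mathsf T}.
\end{equation}
We move each vertex $x$ of $h\mathcal T$ to $x+\varepsilon Q(x)$, where $\varepsilon>0$ is small and independent of $h$. Let $\Phi_h$ be the resulting piecewise affine map, restricted to $B_{3R}$. For $h\le1$,
\begin{equation}\label{eq:close}
|\Phi_h(x)-x|+|D\Phi_h(x)-I|\le C\varepsilon\qquad\text{a.e. in }B_{3R}.
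\end{equation}
Hence, for small $\varepsilon$, the map $\Phi_h$ is uniformly bi-Lipschitz. By the contraction principle, every point of $B_R$ has its preimage in $B_{3R/2}$. The images of the simplices of $h\mathcal T$ contained in $B_{3R}$ are called \emph{bent simplices}; they are ordinary straight-sided simplices. For small $h$ they form a conforming, shape-regular, quasi-uniform mesh that covers $B_R$.

Fix $\ell_0,\kappa>0$, independent of $h$ and of small $\varepsilon\ge0$, such that every bent simplex $K$ has diameter at most $\ell_0h$ and
\begin{equation}\label{eq:inverse}
\|\nabla v\|_K^2\le\tfrac12\kappa^2h^{-2}\|v\|_K^2,\qquad v\in P^k(K).
\end{equation}

\section{Main Results}\label{sec:main}
\subsection{Absence of Flat Bands}
The Kuhn triangulation consists of the simplices $m+\{0\le x_{\pi(1)}\le\dots\le x_{\pi(d)}\le1\}$, where $m\in\Z^d$ and $\pi$ is a permutation. Let $\one=(1,\dots,1)$. For $s>0$, let $\mathcal T_s$ be the image of this triangulation under the linear map that multiplies $\one$ by $s$ and fixes $\one^\perp$. \textbf{The first result} supplies the patterns that we need.

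\begin{theorem}\label{thm:flat}
For all $d,k\ge1$, the pattern $\mathcal T_s$ has no flat band, except possibly for finitely many values of $s$.
\end{theorem}

In particular, $s$ can be taken as close to $1$ as we wish. For $k=1$ every $s$ is allowed, because the only branch vanishes at $\theta=0$ and does not vanish identically.

\subsection{Uniform Observability without Filtering}
The bent mesh has to be used only at distance greater than $O(h)$ from the boundary.

\begin{assumption}\label{ass}
\begin{enumerate}
\item[\textbf{(A1)}] The pattern $\mathcal T$ has no flat band.
\item[\textbf{(A2)}] There is $L_0\ge1$, independent of $h$, with the following two properties. Every $u\in V_h$ belongs to $P^k(K)$ on each bent simplex $K\subset\Omega\setminus\Sigma_{L_0h}$. The space $V_h$ contains each Lagrange basis function of the bent mesh that is supported in $\Omega\setminus\Sigma_{L_0h}$.
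\end{enumerate}
\end{assumption}

The span of the bent Lagrange basis functions supported in $\Omega$ satisfies (A2). For this space, \eqref{eq:cfl} holds with $\Delta t$ proportional to $h$. Thus, by Theorem~\ref{thm:flat}, Assumption~\ref{ass} can be met for all $\Omega$, $d$ and $k$. Condition (A2) also allows any boundary-fitted mesh, with straight or curved elements, that agrees with the bent mesh outside a layer of width $O(h)$. No shape regularity is required inside that layer.

\textbf{The second result} applies to all discrete solutions.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, there are positive constants $\varepsilon_0,h_0,L,C$, depending only on $\Omega,R,k,\mathcal T,a,L_0$, such that the following holds for $0<\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item[(i)] If $h\le h_0$ and $T\ge C/\varepsilon$, every solution of \eqref{eq:semi} satisfies
\begin{equation}\label{eq:obs1}
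\En(u)\le\frac{C}{\varepsilon T}\int_0^T\frac1h\|\nabla u(t)\|^2_{\Sigma_{Lh}}\dd t .
\end{equation}
\item[(ii)] For every $\delta>0$ there are $h_1,T_1,C_1>0$, depending also on $\varepsilon$ and $\delta$, such that for $h\le h_1$ and $T\ge T_1$ every solution of \eqref{eq:semi} satisfies
\begin{equation}\label{eq:obs2}
\En(u)\le C_1\int_0^T\|u_t(t)\|^2_{\Sigma_\delta}\dd t .
\end{equation}
\item[(iii)] Under \eqref{eq:cfl}, both statements hold for \eqref{eq:leap} with $T=J\Delta t$, $J\in\mathbb N$, and with constants depending also on $\sigma$. Here $\En$, $u$, $u_t$ and $\int_0^T$ are replaced by $\En^{\Delta t}$, $u^n$, $D_tu^n$ and $\Delta t\sum_{n=0}^{J-1}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The observation in \eqref{eq:obs1} uses a fixed number of layers of cells. It is a discrete boundary flux: for smooth $\Omega$ and smooth $u$ vanishing on $\partial\Omega$, the quantity $h^{-1}\|\nabla u\|^2_{\Sigma_{Lh}}$ tends to $L\|\partial_\nu u\|^2_{L^2(\partial\Omega)}$. The observation time is independent of $h$, but we do not claim that it equals the optimal time for \eqref{eq:wave}.
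\end{remark}

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm:main}(ii), let $\Pi_h$ be the $L^2$ projection onto $V_h$. The following statements hold with constants independent of $h\le h_1$.
\begin{enumerate}
\item[(a)] Every initial state in $V_h\times V_h$ of the system $y_{tt}+A_hy=\Pi_hF$ can be driven to rest at time $T_1$ by a control $F$ that vanishes outside $\Sigma_\delta$ and satisfies $\int_0^{T_1}\|F\|^2\dd t\le C\En(y)(0)$.
\item[(b)] Let $0\le\beta\in L^\infty(\Omega)$ be bounded below by a positive constant on $\Sigma_\delta$. Every solution of $u_{tt}+A_hu+\Pi_h(\beta u_t)=0$ satisfies $\En(u)(t)\le Ce^{-ct}\En(u)(0)$ for $t\ge0$.
\end{enumerate}
\end{corollary}

\subsection{Observation on Part of the Boundary}
A \emph{grading} is a function $g\in C^1[0,1]$ with $g(0)=0$, $g(1)=1$ and $g'>0$. It defines the grid $x_j=g(j/N)$, $0\le j\le N$, with $h=1/N$. \textbf{The last two results} show that partial observation depends on the degree.

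\begin{theorem}\label{thm:cube}
Let $g\in C^2[0,1]$ be a grading with $g''<0$. Let $V_h\subset H^1_0((0,1)^d)$ be the space of continuous piecewise multilinear functions on the product grid, and let $\Gamma_0$ be the union of the faces $\{x_\ell=1\}$, $1\le\ell\le d$. There are $T_0,C>0$, independent of $N$, such that every solution of \eqref{eq:semi} satisfies
\[
\En(u)\le C\int_0^{T}\|\partial_\nu u(t)\|^2_{L^2(\Gamma_0)}\dd t,\qquad T\ge T_0 .
\]
The analogous statement holds for \eqref{eq:leap} under \eqref{eq:cfl}.
\end{theorem}

For $d=1$, uniform observability on concave grids is due to \cite{EMZ}.

\begin{theorem}\label{thm:nogo}
Let $k\ge2$, let $g$ be any grading other than the identity, and let $V_h\subset H^1_0(0,1)$ be the $P^k$ space on its grid. There are $x_*<1$ and $c>0$ such that, for every $T>0$ and all sufficiently large $N$, some nonzero solution of \eqref{eq:semi} satisfies
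\[
\int_0^T\!\!\int_{x_*}^1\big(|u_t|^2+|u_x|^2\big)\dd x\dd t\le e^{-cN}\En(u).
\]
\end{theorem}

\begin{remark}
For the uniform grid, exponential failure of observation from the last cell is proved in \cite[Theorems 3.3 and 4.3]{Aydin}. Since one end of an interval satisfies the geometric control condition, Theorem~\ref{thm:nogo} shows that smooth grading does not restore uniform observability for all regions with that property when $k\ge2$.
\end{remark}

\section{Proof of Main Results}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm:flat}}
We first reduce the question to two quasi-momenta, and then treat the degenerate limit $s=0$.

\begin{lemma}\label{lem:two}
Let $\bK,\bM$ be Hermitian matrix trigonometric polynomials with $\bM>0$. The pair has no flat band if and only if there are $\theta_1,\theta_2$ at which its sets of generalized eigenvalues are disjoint.
\end{lemma}
\begin{proof}
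A flat band is an eigenvalue at every $\theta$. Conversely, suppose there is none, and let $\mu_1,\dots,\mu_q$ be the eigenvalues at an arbitrary $\theta_1$. Then $\prod_j\det(\bK(\theta)-\mu_j\bM(\theta))$ is a product of nonzero trigonometric polynomials. It is therefore nonzero at some $\theta_2$.
\end{proof}

We shall use the one-dimensional Rellich identity. If $u$ is smooth on $[0,t_1]$, $u(0)=0$, $v=(t_1-t)u'$ and $\mu\in\R$, then integration by parts gives
\begin{equation}\label{eq:rellich}
\re\int_0^{t_1}(u'\bar v'-\mu u\bar v)\dd t=-\frac{t_1}2|u'(0)|^2-\frac12\int_0^{t_1}\big(|u'|^2+\mu|u|^2\big)\dd t .
\end{equation}

\begin{lemma}\label{lem:ucp}
Let $W_1$ be the $P^k$ space of the Kuhn triangulation, let $\partial=\one\cdot\nabla$, and let $\mu\ge0$. If $u\in W_1$ satisfies $(\partial u,\partial v)=\mu(u,v)$ for all $v\in W_1$, then $u=0$.
\end{lemma}
\begin{proof}
Suppose $u\ne0$. Among the finitely many cubes $m+[0,1]^d$ on which $u\not\equiv0$, choose one with $m\cdot\one$ minimal. After a translation it is $\square=[0,1]^d$. Then $u$ vanishes on the cubes $\square-e$, $e\in\{0,1\}^d\setminus\{0\}$. In particular, it vanishes on the faces $\{x_i=0\}$ of $\square$.

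The interior facets of the triangulation of $\square$ lie in the hyperplanes $\{x_i=x_j\}$, to which $\one$ is tangent. So $\partial u$ is continuous on $\square$, and piecewise of degree at most $k-1$. The function $1-\max_ix_i$ is affine on each simplex of $\square$. Hence
\[
v:=\big(1-\max_ix_i\big)\,\partial u
\]
is continuous and piecewise $P^k$ on $\square$, and it vanishes on the faces $\{x_i=1\}$. Extend $v$ to an element of $W_1$ by assigning the value zero to all Lagrange nodes outside $\square$. The nodes where $v\neq0$ lie in $[0,1)^d$, so $v$ is supported in the cubes $\square-e$, $e\in\{0,1\}^d$. Only $\square$ contributes to the equation for $u$, and therefore
\[
\int_\square(\partial u\,\partial\bar v-\mu u\bar v)\dd x=0 .
\]
Fiber $\square$ by the segments $x+t\one$, $0\le t\le t_1(x)$, that start on the faces $\{x_i=0\}$. Each segment lies in one simplex, and along it $u(0)=0$ and $v=(t_1-t)u'$. Integrating \eqref{eq:rellich} over the segments shows that $\partial u=0$ in $\square$. Hence $u=0$ in $\square$, a contradiction.
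\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
On the Kuhn triangulation, let $\bK^\parallel$ and $\bK^\perp$ be the symbols of $(\partial u,\partial v)$ and $(\nabla^\perp u,\nabla^\perp v)$, where $\nabla^\perp$ is the component of the gradient orthogonal to $\one$. After a linear change of variables, the symbols of $\mathcal T_s$ are positive multiples of $\bK^\parallel+ds^2\bK^\perp$ and $\bM$.

The pair $(\bK^\parallel,\bM)$ has no flat band. Indeed, a flat band $\mu$ would be nonnegative, and $\bK^\parallel-\mu\bM$ would be a singular matrix over the field of rational functions in $e^{\mathrm i\theta_1},\dots,e^{\mathrm i\theta_d}$. Clearing denominators gives a nonzero kernel vector of trigonometric polynomials. Its coefficients are the nodal values of a nonzero $u\in W_1$, which contradicts Lemma~\ref{lem:ucp}. (This passage from flat bands to compactly supported eigenfunctions is standard; see \cite{Kuch}.)

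Choose two quasi-momenta $\theta',\theta''$ for $(\bK^\parallel,\bM)$ as in Lemma~\ref{lem:two}. At each of them, $\det(\bK^\parallel+ds^2\bK^\perp-\mu\bM)$ is a polynomial in $\mu$ whose leading coefficient is nonzero and independent of $s$. The resultant of these two polynomials is a polynomial in $s$ that does not vanish at $s=0$. Outside its finitely many zeros, $\mathcal T_s$ has no flat band, by Lemma~\ref{lem:two}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We construct a multiplier in Lemmas~\ref{lem:escape} and~\ref{lem:mult}, derive resolvent estimates in Lemmas~\ref{lem:res1} and~\ref{lem:res2}, and pass to the time domain in Lemma~\ref{lem:time}. Throughout, $\varepsilon$ and $h$ are small. In the first three lemmas the constants are independent of $\varepsilon$.

\begin{lemma}\label{lem:escape}
Under (A1), there are real trigonometric polynomials $p^{(1)},p^{(2)}$ on $\T$, of mean zero, and a constant $C$ with the following property. For every $\mu\in\R$, one of them, denoted by $p$, satisfies
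\begin{equation}\label{eq:escape}
p(\theta)|\xi|^2\ge|\xi|^2-C\,|(\bH(\theta)-\mu)\xi|^2,\qquad\theta\in\T,\ \xi\in\mathbb C^q .
\end{equation}
\end{lemma}
\begin{proof}
Take $\theta_1,\theta_2$ from Lemma~\ref{lem:two}, and let $4\gamma>0$ be the distance between the spectra of $\bH(\theta_1)$ and $\bH(\theta_2)$. The set $\mathcal N_i=\{\theta:\|\bH(\theta)-\bH(\theta_i)\|<\gamma\}$ is open and nonempty. So there is a continuous real function of mean zero that equals $2$ outside $\mathcal N_i$. A Fej\'er mean $p^{(i)}$ of this function, of sufficiently high order, has mean zero and is at least $1$ outside $\mathcal N_i$.

Given $\mu$, choose $i$ so that $\mu$ is at distance at least $2\gamma$ from the spectrum of $\bH(\theta_i)$. On $\mathcal N_i$ we then have $|(\bH(\theta)-\mu)\xi|\ge\gamma|\xi|$. Thus \eqref{eq:escape} holds with $C=\gamma^{-2}(1+\max_i\|p^{(i)}\|_\infty)$.
\end{proof}

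Let $0\le\lambda\le\kappa/h$, and let $p=\sum_{m\ne0}p_me^{\mathrm i\theta\cdot m}$ be the polynomial assigned to $\mu=\lambda^2h^2$. Define on $W_h$
\begin{equation}\label{eq:Z}
P:=\sum_mp_mS_m,\qquad Z:=\frac1{\varepsilon h}\sum_mc_m(S_m-I),\qquad c_m:=\frac{p_m}{a\cdot m}.
\end{equation}
The sums are finite and only two sets of coefficients occur, so there is no small divisor problem.

The pullback of the Helmholtz form by $\Phi_h$ is
\[
b(w,v):=\int_{B_{3R}}\big(\alpha\nabla w\cdot\nabla\bar v-\lambda^2\rho\,w\bar v\big)\dd x,\qquad
\rho=\det D\Phi_h,\quad\alpha=\rho\,(D\Phi_h)^{-1}(D\Phi_h)^{-\mathsf T}.
\]
Let $b_0(w,v):=(\nabla w,\nabla v)-\lambda^2(w,v)$, and set
\[
r(w):=\sup_{0\ne v\in W_h}\frac{|b(w,v)|}{\|v\|_\lambda},\qquad
r_0(w):=\sup_{0\ne v\in W_h}\frac{|b_0(w,v)|}{\|v\|_\lambda}.
\]
The next lemma is the central step. It rests on the fact that, to first order in $\varepsilon$, the translation $S_m$ acts on the bent mesh as a similarity of ratio $1+\varepsilon h\,a\cdot m$.

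\begin{lemma}\label{lem:mult}
There is $\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$, $0\le\lambda\le\kappa/h$ and every $w\in W_h$ supported in $B_{2R}$,
\[
\|w\|_\lambda^2\le4\re b(w,Zw)+C\,r(w)^2 .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: translation of the coefficients.} Let $m$ occur in \eqref{eq:Z}, and let $h|m|<R$. Since $Q$ is quadratic, $Q(x+hm)-Q(x)=h\,DQ(m)x+h^2Q(m)$ is affine in $x$. Piecewise affine interpolation commutes with $S_m$ and reproduces affine maps. We therefore have the exact identity
\[
D\Phi_h(x+hm)-D\Phi_h(x)=\varepsilon h\,DQ(m)\qquad\text{for a.e. }x\in B_{2R}.
\]
At the identity matrix, the derivatives of $F\mapsto\det F$ and $F\mapsto(\det F)F^{-1}F^{-\mathsf T}$ in a direction $H$ are $\operatorname{tr}H$ and $(\operatorname{tr}H)I-H-H^{\mathsf T}$. By \eqref{eq:Q}, the symmetric part of $DQ(m)$ is $(a\cdot m)I$. With \eqref{eq:close} and the mean value theorem we obtain, on $B_{2R}$,
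\begin{equation}\label{eq:shift}
S_m\rho-\rho=\varepsilon h\,d\,(a\cdot m)+O(\varepsilon^2h),\qquad
S_m\alpha-\alpha=\varepsilon h\,(d-2)(a\cdot m)I+O(\varepsilon^2h).
\end{equation}

\emph{Step 2: the commutator.} Since $p$ is real, $c_{-m}=-\overline{c_m}$. Hence $\sum_mc_m$ is purely imaginary, and the terms $c_mI$ do not contribute to $\re b(w,Zw)$. Let $b^m$ be the form with coefficients $S_m\alpha$ and $S_m\rho$. A change of variables gives $\overline{b(w,S_{-m}w)}=b^m(w,S_mw)$. Therefore
\[
2\varepsilon h\re b(w,Zw)=\sum_m\Big(\overline{c_m}\,b(w,S_mw)+c_{-m}\overline{b(w,S_{-m}w)}\Big)
=\sum_m\overline{c_m}\,(b-b^m)(w,S_mw).
\]
By \eqref{eq:shift} and $(a\cdot m)c_m=p_m$, the last sum equals
\[
\varepsilon h\big[d\lambda^2(w,Pw)-(d-2)(\nabla w,\nabla Pw)\big]+O(\varepsilon^2h)\|w\|_\lambda^2 .
\]
It follows that
\begin{equation}\label{eq:comm}
\re b(w,Zw)=\lambda^2(w,Pw)-\tfrac{d-2}2\,b_0(w,Pw)+O(\varepsilon)\|w\|_\lambda^2 .
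\end{equation}

\emph{Step 3: positivity.} By \eqref{eq:inverse} and $\lambda h\le\kappa$, we have $\|v\|_\lambda\le Ch^{-1}\|v\|$ on $W_h$. So \eqref{eq:parseval} gives
\[
\|(\bH-\lambda^2h^2)\widehat w\|_{L^2(\T)}=h^2\sup_{0\ne v\in W_h}\frac{|b_0(w,v)|}{\|v\|}\le Ch\,r_0(w).
\]
Integrate \eqref{eq:escape} with $\xi=\widehat w(\theta)$, multiply by $\lambda^2$, and use $\lambda h\le\kappa$ again. This yields
\[
\lambda^2(w,Pw)\ge\lambda^2\|w\|^2-Cr_0(w)^2=\tfrac12\|w\|_\lambda^2-\tfrac12b_0(w,w)-Cr_0(w)^2 .
\]
Since $\|Pw\|_\lambda\le C\|w\|_\lambda$, we deduce from \eqref{eq:comm} that
\[
\re b(w,Zw)\ge\big(\tfrac12-C\varepsilon\big)\|w\|_\lambda^2-Cr_0(w)\|w\|_\lambda-Cr_0(w)^2 .
\]
Finally, $r_0(w)\le r(w)+C\varepsilon\|w\|_\lambda$ by \eqref{eq:close}. For small $\varepsilon_0$, Young's inequality completes the proof.
\end{proof}

We now return to $\Omega$, and write $B(u,v)=\int_\Omega(\nabla u\cdot\nabla\bar v-\lambda^2u\bar v)$. For $u\in V_h$ and $f=(A_h-\lambda^2)u$, we have $B(u,v)=(f,v)$ for all $v\in V_h$. In particular,
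\begin{equation}\label{eq:equi}
\|u\|_\lambda^2=2\lambda^2\|u\|^2+(f,u).
\end{equation}
By Poincar\'e's inequality there is $\lambda_0=\lambda_0(\Omega)>0$ such that $\|u\|_\lambda\le C\|f\|$ for $\lambda\le\lambda_0$. In the next two proofs we may therefore assume $\lambda\ge\lambda_0$.

We also recall two standard inequalities on Lipschitz domains. For small $t>0$,
\begin{equation}\label{eq:layer}
\|u\|_{\Sigma_t}\le Ct\|\nabla u\|_{\Sigma_{Ct}}\quad(u\in H^1_0(\Omega)),\qquad
\|v\|_{\Sigma_t}\le Ct^{1/2}\|v\|_{H^1(\Omega)}\quad(v\in H^1(\Omega)).
\end{equation}
Both follow by integrating in the transversal direction of each boundary chart.

\begin{lemma}\label{lem:res1}
There is $L$ such that, for all $\lambda\ge0$ and $u\in V_h$,
\[
\|u\|_\lambda^2\le\frac C{\varepsilon^2}\|(A_h-\lambda^2)u\|^2+\frac C{\varepsilon h}\|\nabla u\|^2_{\Sigma_{Lh}} .
\]
\end{lemma}
\begin{proof}
Put $L_1=L_0+\ell_0$, $\Sigma=\Sigma_{(L_1+\ell_0)h}$ and $Y=\|\nabla u\|_{\Sigma_{Lh}}$. By \eqref{eq:layer}, we can take $L\ge L_1+\ell_0$ so large that $\|u\|_\Sigma\le ChY$. The constant $L$ is enlarged once more below.

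Suppose first that $\lambda h\ge\kappa$. Then (A2) and \eqref{eq:inverse} give $\|\nabla u\|^2\le\frac12\lambda^2\|u\|^2+Y^2$. Since $\lambda^2\|u\|^2=\|\nabla u\|^2-(f,u)$, we get $\frac12\lambda^2\|u\|^2\le Y^2+\|f\|\|u\|$. The claim follows from \eqref{eq:equi}.

Now let $\lambda_0\le\lambda\le\kappa/h$. Call a Lagrange node of the bent mesh \emph{retained} if it lies in $\Omega\setminus\Sigma_{L_1h}$. A bent simplex with a retained node lies in $\Omega\setminus\Sigma_{L_0h}$. A bent simplex with a node that is not retained meets $\Omega$ only within $\Sigma$. Call a simplex \emph{mixed} if it has nodes of both kinds.

Let $v$ belong to $V_h$, or be any continuous piecewise $P^k$ function on the bent mesh. Define $Xv$ as the Lagrange function that equals $v$ at the retained nodes and vanishes at the others. By (A2), $Xv\in V_h$. By scaling, $\|Xv\|_K\le C\|v\|_K$ on each simplex with a retained node. The difference $u-Xu$ vanishes outside $\Sigma$, so \eqref{eq:inverse} on the mixed simplices gives
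\begin{equation}\label{eq:uXu}
\|u-Xu\|_\lambda\le\|\nabla u\|_\Sigma+Ch^{-1}\|u\|_\Sigma\le CY .
\end{equation}
The integrands of $B(Xu,v)$ and $B(u,Xv)$ agree outside the mixed simplices. By \eqref{eq:inverse} and $\lambda h\le\kappa$, these simplices contribute at most $Ch^{-2}\|u\|_\Sigma\|v\|_\Sigma$. Since $B(u,Xv)=(f,Xv)$, we obtain
\begin{equation}\label{eq:cut}
|B(Xu,v)|\le C\|f\|\,\|v\|_\Omega+Ch^{-1}Y\,\|v\|_\Sigma .
\end{equation}

Let $w=(Xu)\circ\Phi_h$, extended by zero. Then $w\in W_h$ and $\supp w\subset B_{2R}$. For $v\in W_h$, put $\tilde v=v\circ\Phi_h^{-1}$ on $\Omega$, so that $b(w,v)=B(Xu,\tilde v)$. From \eqref{eq:cut}, \eqref{eq:layer} and $\lambda\ge\lambda_0$,
\[
r(w)\le C\|f\|+Ch^{-1/2}Y .
\]
Next, for almost every $x$,
\[
|Zw(x)|\le\varepsilon^{-1}\sum_m|c_m||m|\int_0^1|\nabla w(x+thm)|\dd t .
\]
Hence $\|Zw\|\le C\varepsilon^{-1}\|\nabla w\|$. If $\Phi_h(x)\in\Sigma$, then $\Phi_h(x+thm)$ lies within $Ch$ of $\partial\Omega$. For $L$ large, this and \eqref{eq:uXu} give
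\[
\|\widetilde{Zw}\|_\Sigma\le C\varepsilon^{-1}\|\nabla Xu\|_{\Sigma_{Lh}}\le C\varepsilon^{-1}Y .
\]
Apply \eqref{eq:cut} to $\widetilde{Zw}$ and use Lemma~\ref{lem:mult}:
\[
\|w\|_\lambda^2\le C\varepsilon^{-1}\|f\|\,\|w\|_\lambda+C(\varepsilon h)^{-1}Y^2+C\|f\|^2 .
\]
We conclude by Young's inequality, the bound $\|Xu\|_\lambda\le C\|w\|_\lambda$, and \eqref{eq:uXu}.
\end{proof}

\begin{lemma}\label{lem:res2}
Let $\omega=\Sigma_\delta$. There is $G=G(\varepsilon,\delta)$ such that, for small $h$, all $\lambda\ge0$ and all $u\in V_h$,
\[
\|u\|_\lambda^2\le G^2\|(A_h-\lambda^2)u\|^2+G^2\lambda^2\|u\|_\omega^2 .
\]
\end{lemma}
\begin{proof}
Here constants may depend on $\varepsilon$ and $\delta$. Let $I_h$ be Lagrange interpolation on the bent mesh. For real $\chi\in C_c^\infty(\Omega)$, $v\in V_h$ and small $h$, (A2) gives $I_h(\chi v)\in V_h$. The error $e_\chi(v)=I_h(\chi v)-\chi v$ is supported in the union $U_\chi$ of the bent simplices that meet $\supp\nabla\chi$. It satisfies the superapproximation estimate (cf.\ \cite{NS})
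\begin{equation}\label{eq:super}
\|e_\chi(v)\|+h\|\nabla e_\chi(v)\|\le Ch^2\|v\|_{H^1(U_\chi)}\le Ch\|v\|_{U_\chi}.
\end{equation}
Indeed, on a simplex $K$ the left side is at most $Ch^{k+1+d/2}|\chi v|_{W^{k+1,\infty}(K)}$. The derivatives of $v$ of order $k+1$ vanish, and inverse inequalities bound the others.

Choose $\chi$ with $\chi=1$ on $\Omega\setminus\Sigma_{\delta/2}$, and write $U=U_\chi$ and $w=I_h(\chi u)$. For small $h$ we have $U\subset\omega$, $w=u$ outside $\omega$, and $w=0$ on $\Sigma_{Lh}$.

If $\lambda h\ge\kappa$, consider the identity $-\re B(u,w)=-\re(f,w)$. By \eqref{eq:inverse}, a simplex $K$ on which $\chi=1$ contributes at least $\frac12\lambda^2\|u\|_K^2$ to the left side. The remaining contributions come from $U$ and are bounded by $C\lambda^2\|u\|_\omega^2$. Hence $\lambda^2\|u\|^2\le C\lambda^2\|u\|_\omega^2+C\|f\|\|u\|$, and \eqref{eq:equi} gives the claim.

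Let now $\lambda_0\le\lambda\le\kappa/h$. For $v\in V_h$, integration by parts gives
\[
B(w,v)=(f,I_h(\chi v))-(2\nabla\chi\cdot\nabla u+u\Delta\chi,\,v)+B(e_\chi(u),v)-B(u,e_\chi(v)).
\]
Use the first bound in \eqref{eq:super} for $e_\chi(u)$ and the second for $e_\chi(v)$. With \eqref{eq:inverse} and $\lambda^2h\le\kappa\lambda$, we find
\[
\|(A_h-\lambda^2)w\|\le C\big(\|f\|+\|\nabla u\|_U+\lambda\|u\|_\omega\big).
\]
Lemma~\ref{lem:res1}, applied to $w$, then yields
\begin{equation}\label{eq:int1}
\lambda^2\|u\|^2\le\lambda^2\|w\|^2+\lambda^2\|u\|_\omega^2\le C\big(\|f\|^2+\|\nabla u\|_U^2+\lambda^2\|u\|_\omega^2\big).
\end{equation}
To estimate $\|\nabla u\|_U$, take $0\le\psi\in C_c^\infty(\omega)$ equal to $1$ near $\supp\nabla\chi$. From $B(u,\psi u)=(f,I_h(\psi u))-B(u,e_\psi(u))$ and \eqref{eq:super},
\[
\|\nabla u\|_U^2\le\int_\Omega\psi|\nabla u|^2\le C\big(\|f\|+\|\nabla u\|+\lambda^2\|u\|_\omega\big)\|u\|_\omega .
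\]
Insert this into \eqref{eq:int1} and use \eqref{eq:equi}. Since $\lambda\ge\lambda_0$, the terms $\|\nabla u\|\|u\|_\omega$ and $\|f\|\|u\|$ can be absorbed by Young's inequality.
\end{proof}

The passage from resolvent estimates to observability is the time cutoff argument of Burq and Zworski \cite{BZ}; see also \cite{Miller}, and \cite{EZZ} for discrete time. We give the proof in the form needed here, which requires no uniform upper bound on the observation.

\begin{lemma}\label{lem:time}
Let $O$ be a linear map from $V_h$ to a Hilbert space, let $\omega\subset\Omega$ be open or empty, and let $G\ge1$. Suppose that
\begin{equation}\label{eq:hautus}
\|v\|_\lambda^2\le G^2\|(A_h-\lambda^2)v\|^2+\|Ov\|^2+G^2\lambda^2\|v\|_\omega^2,\qquad\lambda\ge0,\ v\in V_h .
\end{equation}
There is $C=C(\Omega)$ such that, for $T\ge CG$, every solution of \eqref{eq:semi} satisfies
\[
T\,\En(u)\le C\int_0^T\big(\|Ou\|^2+G^2\|u_t\|_\omega^2\big)\dd t .
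\]
Under \eqref{eq:cfl}, the discrete analogue holds for \eqref{eq:leap}, with $C=C(\Omega,\sigma)$.
\end{lemma}
\begin{proof}
Fix $\phi_0\in C_c^\infty(0,1)$ with $0\le\phi_0\le1$ and $\phi_0=1$ on $[\frac14,\frac34]$. Let $T\ge8$, $\phi(t)=\phi_0(t/T)$ and $w=\phi u$. Then $w_{tt}+A_hw=2\phi'u_t+\phi''u$. By Poincar\'e's inequality,
\[
\|w_{tt}+A_hw\|\le CT^{-1}\En^{1/2},\qquad\|w_t\|_\omega\le\|u_t\|_\omega+CT^{-1}\En^{1/2}.
\]
Apply \eqref{eq:hautus} to the Fourier transform of $w$ in time, at frequency $\tau$ and with $\lambda=|\tau|$. Integrating in $\tau$ gives
\[
T\En\le\int_\R\big(\|\nabla w\|^2+\|w_t\|^2\big)\dd t
\le\frac{CG^2}T\En+\int_0^T\big(\|Ou\|^2+2G^2\|u_t\|_\omega^2\big)\dd t .
\]
The first term on the right is absorbed when $T/G$ is large.

For \eqref{eq:leap}, put $u^{n+1/2}=\frac12(u^n+u^{n+1})$. Then
\[
2\En^{\Delta t}=\|D_tu^n\|^2-\tfrac{(\Delta t)^2}4\|\nabla D_tu^n\|^2+\|\nabla u^{n+1/2}\|^2 .
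\]
By \eqref{eq:cfl}, $\|\nabla(u^{n+1/2}-u^n)\|^2=\frac{(\Delta t)^2}4\|\nabla D_tu^n\|^2\le(1-\sigma)\|D_tu^n\|^2$. So $\En^{\Delta t}$ is comparable to $\|D_tu^n\|^2+\|\nabla u^n\|^2$ for every $n\in\Z$.

Let $\phi^n=\phi(n\Delta t)$ and $w^n=\phi^nu^n$, and let $D_t^2$ be the centered second difference quotient. Then
\begin{align*}
D_t^2w^n+A_hw^n&=(D_t\phi^n)D_tu^n+(D_t\phi^{n-1})D_tu^{n-1}+(D_t^2\phi^n)u^n,\\
D_tw^n&=\phi^{n+1}D_tu^n+(D_t\phi^n)u^n .
\end{align*}
These expressions obey the same bounds as before. The first vanishes unless $0\le n\le J$, while $w^n$ and $D_tw^n$ vanish unless $0\le n<J$. Take Fourier series in $n$, and put $\lambda=\frac2{\Delta t}|\sin\frac{\tau\Delta t}2|$. The symbol of $D_t$ has modulus $\lambda$, and that of $D_t^2$ is $-\lambda^2$. Moreover, $\phi^n=\phi^{n+1}=1$ for at least $J/4$ indices. Applying \eqref{eq:hautus} and Parseval's identity, we conclude as above.
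\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:res1}, \eqref{eq:hautus} holds with $G=C/\varepsilon$, $\omega=\emptyset$ and $Ov=C(\varepsilon h)^{-1/2}\nabla v|_{\Sigma_{Lh}}$. By Lemma~\ref{lem:res2}, it also holds with $O=0$ and $\omega=\Sigma_\delta$. Lemma~\ref{lem:time} now gives (i), (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Equip $V_h\times V_h$ with the energy norm. The free evolution is unitary, and the adjoint of the control operator is $(u,u_t)\mapsto u_t|_{\Sigma_\delta}$. So (a) is the statement dual to \eqref{eq:obs2}; see \cite{Lions}.

For (b) we follow Haraux \cite{Haraux}. Let $y$ solve \eqref{eq:semi} with the initial data of $u$. The energy estimate for $u-y$ gives $\sup_{[0,T_1]}\|u_t-y_t\|\le\int_0^{T_1}\|\beta u_t\|\dd t$. Hence, by \eqref{eq:obs2},
\[
\En(u)(0)\le C_1\int_0^{T_1}\|y_t\|^2_{\Sigma_\delta}\dd t\le C\int_0^{T_1}\!\!\int_\Omega\beta|u_t|^2=C\big(\En(u)(0)-\En(u)(T_1)\big).
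\]
Thus the energy decreases by a fixed factor on each time interval of length $T_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cube}}
We need a one-dimensional estimate that holds for every real spectral parameter.

\begin{lemma}\label{lem:1d}
In the setting of Theorem~\ref{thm:cube} with $d=1$, for all $\mu\in\R$ and $u\in V_h$,
\[
\|u'\|^2\le C\|(A_h-\mu)u\|^2+C|u'(1)|^2 .
\]
\end{lemma}
\begin{proof}
We may take $u$ real. Put $f=(A_h-\mu)u$, $h_j=x_j-x_{j-1}$, $u_j=u(x_j)$ and $s_j=(u_j-u_{j-1})/h_j$. The hypotheses on $g$ give $ch\le h_j\le Ch$ and $h_j^2-h_{j+1}^2\ge ch^3$. We have
\begin{equation}\label{eq:1denergy}
\|u'\|^2=\mu\|u\|^2+(f,u).
\end{equation}
This proves the claim for $\mu\le1$, by Poincar\'e's inequality. It also proves it for $\mu\ge2\|A_h\|$, since then $\|u'\|^2\le\frac12\mu\|u\|^2\le|(f,u)|$. So let $1\le\mu\le Ch^{-2}$.

For affine $v$ on the $j$-th cell, $\int_{x_{j-1}}^{x_j}(u'v'-\mu uv)=p_j^+v(x_j)-p_j^-v(x_{j-1})$, where
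\[
p_j^+=s_j-\tfrac{\mu h_j}6(u_{j-1}+2u_j),\qquad p_j^-=s_j+\tfrac{\mu h_j}6(2u_{j-1}+u_j).
\]
Thus $p_j^+-p_{j+1}^-=F_j$, where $F_j$ is the inner product of $f$ with the $j$-th hat function. Also,
\[
p_j^+-p_j^-=-\tfrac{\mu h_j}2(u_{j-1}+u_j),\qquad p_j^++p_j^-=2s_j\big(1-\tfrac{\mu h_j^2}{12}\big).
\]
Multiply these two identities, and set $\zeta_j=\mu-\mu^2h_j^2/12$. We find
\[
e_j:=(p_j^+)^2+\zeta_ju_j^2=(p_j^-)^2+\zeta_ju_{j-1}^2 .
\]
Consequently, for $1\le j<N$,
\begin{equation}\label{eq:step}
e_{j+1}-e_j=\tfrac{\mu^2}{12}(h_j^2-h_{j+1}^2)u_j^2-F_j(p_j^++p_{j+1}^-).
\end{equation}
Since $u_0=u_N=0$, we have $e_1\ge0$ and $e_N=s_N^2(1+\mu h_N^2/6)^2\le Cs_N^2$.

Let $Y=s_N^2+\|f\|(\|u'\|+\sqrt\mu\|u\|)$. We have $\sum_jF_j^2\le Ch\|f\|^2$ and $\mu h\le C\sqrt\mu$. So the Cauchy--Schwarz inequality gives $\sum_j|F_j||p_j^++p_{j+1}^-|\le CY$. Summing \eqref{eq:step}, we obtain
\[
\max_je_j\le CY,\qquad\mu^2h^3\sum_ju_j^2\le CY .
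\]
Since $\mu u_j^2\le e_j+\mu^2h_j^2u_j^2/12$, it follows that $\mu\|u\|^2\le CY$. By \eqref{eq:1denergy}, also $\|u'\|^2\le CY$. Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
The space $V_h$ is a tensor product, and $A_h$ is the sum of the one-dimensional operators acting in each variable. Expand $u\in V_h$ and $f=(A_h-\lambda^2)u$ in an orthonormal eigenbasis of the operator in the variables other than $x_\ell$. The coefficient of $u$ attached to a transversal eigenvalue $\mu'$ satisfies Lemma~\ref{lem:1d} with $\mu=\lambda^2-\mu'$. Summing over the basis gives
\[
\|\partial_\ell u\|^2\le C\|f\|^2+C\|\partial_\ell u\|^2_{L^2(\{x_\ell=1\})}.
\]
Sum over $\ell$ and use $\lambda^2\|u\|^2=\|\nabla u\|^2-(f,u)$. This proves \eqref{eq:hautus} with $G=C$, $\omega=\emptyset$ and $Ou=C\partial_\nu u|_{\Gamma_0}$. Lemma~\ref{lem:time} completes the proof.
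\end{proof}

\subsection{Proof of Theorem~\ref{thm:nogo}}
In this subsection all functions are real. We first locate two stop bands, one above the discrete spectrum and one inside it.

On $P^k(0,1)$, consider the form $\beta_E(u,v)=\int_0^1(u'v'-Euv)$ and the quotient $\|u'\|^2/\|u\|^2$. Let $E_0$ be the maximum of this quotient over the \emph{bubbles}, that is, the polynomials vanishing at both ends. Let $E_-\le E_+$ be its maxima over the two parity classes about $\frac12$. These classes are orthogonal for $\beta_E$. Hence a maximizer $\psi_\pm$ for $E_\pm$ satisfies $\beta_{E_\pm}(\psi_\pm,v)=0$ for all $v\in P^k$.

\begin{lemma}\label{lem:gap}
For $k\ge2$ we have $E_0<E_-$. Let $\mathcal I$ be a compact interval in $\mathcal G:=(E_0,E_-)\cup(E_+,\infty)$. There are $\vartheta<1$ and $C$ such that every solution of $A_hu=\mu u$ has the following properties. If $\mu h_j^2\in\mathcal I$, then $|u|\le C(|u_{j-1}|+|u_j|)$ on the $j$-th cell. If also $\mu h_{j+1}^2\in\mathcal I$, then $|u_j|\le\vartheta\max(|u_{j-1}|,|u_{j+1}|)$.
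\end{lemma}
\begin{proof}
Take a maximizing bubble $u$ with a definite parity. Since $u''$ is not a multiple of $u$, we have $\|u'\|^2=-(u'',u)<\|u''\|\|u\|$. So the quotient of $u'$, which has the opposite parity, exceeds $E_0$. If the maximum in the class of $u$ were $E_0$, then $\beta_{E_0}(u,v)=0$ for all $v\in P^k$. The choice $v=(1-x)u'$ would contradict \eqref{eq:rellich}. Hence $E_0<E_-$.

For $E>E_0$, the form $\beta_E$ is negative definite on bubbles. So there is a unique polynomial $u$ with given end values $y_0,y_1$ that is $\beta_E$-orthogonal to the bubbles. It depends continuously on $E$, which proves the bound on a cell. It also maximizes $\beta_E(u,u)$ among polynomials with these end values. By parity,
\[
\beta_E(u,u)=s_e(E)(y_0+y_1)^2+s_o(E)(y_0-y_1)^2
\]
with continuous functions $s_e,s_o$. For $E>E_+$ both are negative. For $E_0<E<E_-$, each parity class contains a polynomial with $\beta_E(u,u)>0$. This polynomial is not a bubble, so $s_e$ and $s_o$ are both positive.

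Therefore $|s_e-s_o|\le\vartheta|s_e+s_o|$ on $\mathcal I$ for some $\vartheta<1$, and $s_e+s_o$ has a fixed sign there. After the bubbles are eliminated, the matrix of the $j$-th cell has diagonal entries $(s_e+s_o)/h_j$ and off-diagonal entries $(s_e-s_o)/h_j$, evaluated at $E=\mu h_j^2$. The equation at $x_j$ now gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nogo}]
\emph{Step 1: a barrier.} Since $g'$ is continuous and not constant, there are $0<t_0<t_1<1$ such that $\varrho=(g'(t_1)/g'(t_0))^2$ satisfies $\varrho\ne1$ and $\varrho>E_0/E_-$. Put $E_*=E_-$ if $\varrho<1$, and $E_*=E_+$ if $\varrho>1$. In both cases $\varrho E_*\in\mathcal G$.

Let $\mu_*=E_*N^2/g'(t_0)^2$. Choose $\gamma>0$ with $t_0<t_1-\gamma$ and $t_1+\gamma<1$, and a compact interval $\mathcal I\subset\mathcal G$, such that for large $N$
\begin{equation}\label{eq:barrier}
\mu h_j^2\in\mathcal I\qquad\text{whenever }|\mu-\mu_*|\le\gamma N^2\text{ and }|j/N-t_1|\le\gamma .
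\end{equation}

\emph{Step 2: an eigenfunction with mass to the left of the barrier.} Copies of the maximizer for $E_*$, with suitable signs, join to a continuous function on the integer grid. This function solves the discrete equation with eigenvalue $E_*$. Keep its nodal values on $\ell$ consecutive cells and set the others to zero. The result has norm at least $c\sqrt\ell$, and its residual is bounded independently of $\ell$.

Fix $\ell$ large, and transplant this function to the cells near $g(t_0)$, whose lengths are $(g'(t_0)+o(1))/N$. For large $N$ we obtain $v\in V_h$, supported to the left of $g(t_1-\gamma)$, with
\[
\|v\|=1,\qquad\|(A_h-\mu_*)v\|\le\tfrac12\gamma N^2 .
\]
The projection of $v$ onto the eigenspaces with $|\mu-\mu_*|\le\gamma N^2$ has squared norm at least $\frac34$. Since $\dim V_h<kN$, some normalized eigenfunction $\psi$, with eigenvalue $\mu$ in this range, satisfies $|(\psi,v)|\ge cN^{-1/2}$.

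\emph{Step 3: truncation.} An inverse inequality gives $\|\psi\|_{L^\infty}\le CN^{1/2}$. By \eqref{eq:barrier}, we may iterate Lemma~\ref{lem:gap} at least $\gamma N-C$ times, starting from either end of the cell $K_*$ with index $\lfloor t_1N\rfloor$. Thus $\|\psi\|_{L^\infty(K_*)}\le e^{-cN}$ for large $N$.

For $z\in V_h$, let $z^\flat\in V_h$ equal $z$ to the left of $K_*$, vanish to the right of $K_*$, and be affine on $K_*$. Put $w=\psi^\flat$, so that $\|w\|\ge|(w,v)|=|(\psi,v)|\ge cN^{-1/2}$. With $\lambda^2=\mu$ we have $B(\psi,z^\flat)=0$, and the integrands of $B(w,z)$ and $B(\psi,z^\flat)$ agree outside $K_*$. Inverse inequalities therefore give $\|(A_h-\mu)w\|\le e^{-cN}$, after decreasing $c$.

Let $u$ solve \eqref{eq:semi} with data $(w,0)$. By Poincar\'e's inequality, $\En(u)\ge c/N$. The difference $y=u-\cos(\sqrt\mu\,t)w$ has zero data and a source of norm at most $e^{-cN}$. Hence $2\En(y)\le T^2e^{-2cN}$ on $[0,T]$. Since $u=y$ on $(x_*,1)$ with $x_*=g(t_1+\gamma)$, the theorem follows.
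\end{proof}

\section{Conclusions}\label{sec:concl}
In every dimension and for every degree, the standard conforming finite element method can be made uniformly observable near the boundary by the choice of mesh alone. It suffices to bend slightly a periodic triangulation without flat bands, and stretched Kuhn triangulations provide such patterns. Uniformly bounded controls and uniform exponential decay follow, with no filtering and no added viscosity. Observation on part of the boundary is possible for multilinear elements on a cube, whereas for higher degrees an interior stop band defeats smooth grading already on an interval. We have not determined the shortest observation time that mesh design can achieve, nor whether linear elements can be made uniformly observable from every region that satisfies the geometric control condition.

\begin{thebibliography}{99}\small
\bibitem{Ain} M. Ainsworth, \emph{Discrete dispersion relation for hp-version finite element approximation at high wave number}, SIAM J. Numer. Anal., 42 (2004), pp.~553--575.
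\bibitem{Aydin} A. K. Ayd{\i}n, \emph{A propagation condition for uniform boundary observability of semi-discrete wave equations in one dimension}, arXiv:2612.47355.
\bibitem{BIW} H. T. Banks, K. Ito, and C. Wang, \emph{Exponentially stable approximations of weakly damped wave equations}, in Estimation and Control of Distributed Parameter Systems, Birkh\"auser, 1991, pp.~1--33.
\bibitem{BLR} C. Bardos, G. Lebeau, and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim., 30 (1992), pp.~1024--1065.
\bibitem{BMZ} U. Biccari, A. Marica, and E. Zuazua, \emph{Propagation of one and two-dimensional discrete waves under finite difference approximation}, Found. Comput. Math., 20 (2020); arXiv:1806.09313.
\bibitem{BZ} N. Burq and M. Zworski, \emph{Geometric control in the presence of a black box}, J. Amer. Math. Soc., 17 (2004), pp.~443--471.
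\bibitem{CM} C. Castro and S. Micu, \emph{Boundary controllability of a linear semi-discrete 1-D wave equation derived from a mixed finite element method}, Numer. Math., 102 (2006), pp.~413--462.
\bibitem{CMM} C. Castro, S. Micu, and A. M\"unch, \emph{Numerical approximation of the boundary control for the wave equation with mixed finite elements in a square}, IMA J. Numer. Anal., 28 (2008), pp.~186--214.
\bibitem{CMS} G. Cox, S. MacLachlan, and L. Steeves, \emph{Unique continuation principles for finite-element discretizations of the Laplacian}, arXiv:2410.08963.
\bibitem{Erv} S. Ervedoza, \emph{Spectral conditions for admissibility and observability of wave systems: applications to finite element schemes}, Numer. Math., 113 (2009), pp.~377--415.
\bibitem{EMZ} S. Ervedoza, A. Marica, and E. Zuazua, \emph{Numerical meshes ensuring uniform observability of one-dimensional waves: construction and analysis}, IMA J. Numer. Anal., 36 (2016), pp.~503--542.
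\bibitem{EZZ} S. Ervedoza, C. Zheng, and E. Zuazua, \emph{On the observability of time-discrete conservative linear systems}, J. Funct. Anal., 254 (2008), pp.~3037--3078.
\bibitem{Haraux} A. Haraux, \emph{Une remarque sur la stabilisation de certains syst\`emes du deuxi\`eme ordre en temps}, Portugal. Math., 46 (1989), pp.~245--258.
\bibitem{IgZ} L. I. Ignat and E. Zuazua, \emph{Convergence of a two-grid algorithm for the control of the wave equation}, J. Eur. Math. Soc., 11 (2009), pp.~351--391.
\bibitem{IZ} J. A. Infante and E. Zuazua, \emph{Boundary observability for the space semi-discretizations of the 1-D wave equation}, M2AN Math. Model. Numer. Anal., 33 (1999), pp.~407--438.
\bibitem{Kuch} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc., 53 (2016), pp.~343--414.
\bibitem{Lions} J.-L. Lions, \emph{Contr\^olabilit\'e exacte, perturbations et stabilisation de syst\`emes distribu\'es, Tome 1}, Masson, Paris, 1988.
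\bibitem{MZquad} A. Marica and E. Zuazua, \emph{On the quadratic finite element approximation of 1-d waves: propagation, observation and control}, SIAM J. Numer. Anal., 50 (2012); arXiv:1112.4297.
\bibitem{MZ} A. Marica and E. Zuazua, \emph{Propagation of 1D waves in regular discrete heterogeneous media: a Wigner measure approach}, Found. Comput. Math., 15 (2015), pp.~1571--1636.
\bibitem{Miller} L. Miller, \emph{Resolvent conditions for the control of unitary groups and their approximations}, J. Spectr. Theory, 2 (2012), pp.~1--55.
\bibitem{NS} J. A. Nitsche and A. H. Schatz, \emph{Interior estimates for Ritz--Galerkin methods}, Math. Comp., 28 (1974), pp.~937--958.
\bibitem{TZ} L. R. Tcheugou\'e T\'ebou and E. Zuazua, \emph{Uniform exponential long time decay for the space semi-discretization of a locally damped wave equation via an artificial numerical viscosity}, Numer. Math., 95 (2003), pp.~563--598.
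\bibitem{Z99} E. Zuazua, \emph{Boundary observability for the finite-difference space semi-discretizations of the 2-D wave equation in the square}, J. Math. Pures Appl., 78 (1999), pp.~523--563.
\bibitem{Z05} E. Zuazua, \emph{Propagation, observation, and control of waves approximated by finite difference methods}, SIAM Rev., 47 (2005), pp.~197--243.
\end{thebibliography}
\end{document}
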